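\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HQ}{{\mathbb H}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\PU}{{\rm PU}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\GEN}[1]{\langle #1 \rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Subgroup separability in complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cocompact lattice of $\PU(n,1)$, $n\ge 2$, has a finitely generated subgroup with unsolvable membership problem, and hence is not subgroup separable. This applies to the fundamental groups of fake projective planes, and it completes the list of the subgroup separable cocompact arithmetic lattices of rank one. The proof produces a single group which embeds virtually in all cocompact lattices of $\PU(n,1)$, $n\ge2$.
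\end{abstract}

\maketitle

A subgroup of a group $\Gamma$ is called separable if it is an intersection of subgroups of finite index, and $\Gamma$ is called subgroup separable (or LERF) if all its finitely generated subgroups are separable. Mal'cev \cite{Mal} showed that membership in a finitely generated separable subgroup of a finitely presented group can be decided by an algorithm. So a finitely generated subgroup with unsolvable membership problem rules out subgroup separability in a strong way. While studying units of integral group rings, del R\'{\i}o, Ruiz Mar\'{\i}n and Zalesski \cite{RRZ} were led to the problem of deciding which arithmetic groups are subgroup separable. For lattices with the congruence subgroup property the answer is negative. The difficulty lies with lattices of rank one and with the cocompact lattices coming from division algebras.

In rank one the real hyperbolic case is well understood. Lattices of $\SL_2(\R)$ and $\SL_2(\C)$ are subgroup separable, by work of Hall \cite{Ha}, Scott \cite{Sc}, Agol \cite{Ag} and Wise \cite{Wi}. Sun \cite{S1,S2} and Bogachev, Slavich and Sun \cite{BSS} proved that no arithmetic lattice of $\SO(n,1)$, $n\ge4$, is subgroup separable. Their arguments amalgamate totally geodesic $3$-manifolds, which do not exist in the complex hyperbolic plane. Badly behaved subgroups of complex hyperbolic lattices have been obtained from holomorphic maps, by Kapovich \cite{Kap} and by Llosa Isenrich and Py \cite{LP}, but this needs a subgroup of finite index with infinite abelianization. No such subgroup is known for the lattices of $\PU(2,1)$ built from cubic division algebras, which include the fundamental groups of fake projective planes.

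In this paper we treat all cocompact lattices of $\PU(n,1)$, $n\ge2$, arithmetic or not. We construct one group $H$, having a finitely generated subgroup with unsolvable membership problem, such that each of these lattices contains a subgroup of finite index of $H$ (Theorem~\ref{Main}). As a consequence we determine the subgroup separable cocompact arithmetic lattices of rank one, and we obtain the same undecidability for many unit groups of orders in division algebras (Theorem~\ref{Consequences}).

The proof has three parts. Bowen \cite{Bow} showed that a representation of a free group can be perturbed, on a subgroup of finite index, into any cocompact lattice, and Kahn and Markovic \cite{KM} found surface groups in all cocompact lattices of $\SL_2(\C)$. We first extend Bowen's theorem to a class of two-dimensional groups. The finite labellings and the passage from real to integral weights are his; the new step is the exact correction of the weights. Secondly, we show that one of these groups has unsolvable membership problem. This combines the Morse theory of Bestvina and Brady \cite{BB}, colourings in the style of Jankiewicz, Norin and Wise \cite{JNW}, and Sun's idea of gluing fibrations that run at different speeds. Counter machines enter as rules on arithmetic progressions, a form in which Kazachkov \cite{Kaz} has used them for right-angled Artin groups. Thirdly, we realize this group by complex reflections in $\PU(2,1)$. Earlier realizations of graph products of cyclic groups in hyperbolic spaces are due to Bourdon \cite{Bou} and Granier \cite{Gr}.

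\bigskip

We first fix some notation. Groups act on discrete sets on the right. For a finite simple graph $\G$ we consider the following group, with one generator for each vertex $v$ and one for each edge $e$:
$$H(\G)=\GEN{\,r_v,\ s_e \mid r_v^3=s_e^4=1,\ r_vs_e=s_er_v \text{ whenever } v\in e\,}.$$
It is a graph product of cyclic groups over the barycentric subdivision of $\G$, so any subset of the generators generates the corresponding graph product. In particular, for an edge $e=uv$ the group $H_e=\GEN{r_u,r_v,s_e}$ is $(C_3*C_3)\times C_4$.

Let $G$ be a connected Lie group. We call a homomorphism $\rho:H(\G)\to G$ \emph{flexible} if for every edge $e=uv$ there is a continuous map $\eta\mapsto s_e(\eta)\in G$, defined for $\eta$ near $1\in G$, such that $s_e(1)=\rho(s_e)$, $s_e(\eta)^4=1$, and $s_e(\eta)$ commutes with $\rho(r_u)$ and $\eta\rho(r_v)\eta^{-1}$.

\begin{lemma}\label{Lift}
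Let a finite group $Q\times Z$ act on a finite set $S$. Let $\Omega$ be a finite free $Q$-set and $\pi:\Omega\to S$ a $Q$-map such that the function $x\mapsto|\pi^{-1}(x)|$ is $Z$-invariant. Then the action of $Q$ on the union of $|Z|$ copies of $\Omega$ extends to an action of $Q\times Z$ for which $\pi$ is equivariant.
\end{lemma}

\begin{proof}
A free $Q$-set over $S$ is determined, up to isomorphism over $S$, by the sizes of its fibres. Thus the union of $|Z|$ copies of $\Omega$ is isomorphic to $\Omega\times Z$ with the map $(\omega,z)\mapsto\pi(\omega)z$, and the latter is a $(Q\times Z)$-set over $S$.
\end{proof}

The following proposition is our source of subgroups in an arbitrary cocompact lattice.

\begin{proposition}\label{Perturb}
Let $\G$ be a finite connected graph with at least one edge and no cycles of length $3$ or $4$, and let $\rho:H(\G)\to G$ be flexible. Let $\Gamma$ be a cocompact lattice of $G$ and $U$ a neighbourhood of $1$ in $G$. Then there are a non-empty finite $H(\G)$-set $\Omega$ and a map $y:\Omega\to\Gamma\backslash G$ such that $y(\omega g)\in y(\omega)\rho(g)U$ for every $\omega\in\Omega$ and every generator $g$.
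\end{proposition}

\begin{proof}
Give $Y=\Gamma\backslash G$ its invariant probability measure and the metric induced by a left invariant Riemannian metric of $G$. Put $|\eta|=d(1,\eta)$. Fix $\epsilon>0$ so small that the maps $s_e(\eta)$ are defined for $|\eta|\le\epsilon$, and that $10\epsilon$ times the number of vertices is less than the injectivity radius of $Y$.

\emph{A continuous model}.
Let $(y_v)$ be a random family of points of $Y$, distributed uniformly subject to $d(y_u,y_v)<\epsilon$ for every edge $uv$. Let $v$ be a vertex with neighbours $v_1,\dots,v_d$, and write $e_i=vv_i$ and $y_{v_i}=y_v\eta_i$. Then $y_v$ is uniform and independent of $(\eta_1,\dots,\eta_d)$. The density $f$ of the latter is proportional to the volume of the set of ways of placing the remaining vertices, so it extends continuously to the product of the closed balls $|\eta_i|\le\epsilon$.

Moreover $f$ is positive there. Indeed, a vertex at distance $2$ from $v$ is adjacent to a unique $v_i$. Place it one third of the way from $y_v$ to $y_{v_i}$, and place the more distant vertices at $y_v$. Then all edges not containing $v$ have length at most $2\epsilon/3$. It follows that the density $f_i$ of $\eta_i$ is also continuous and positive on the closed ball.

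For $e=uv$, let $r_u,r_v,s_e$ act on the pairs $(y,y\eta)$, $|\eta|<\epsilon$, by keeping $\eta$ and multiplying $y$ on the right by $\rho(r_u)$, $\eta\rho(r_v)\eta^{-1}$ and $s_e(\eta)$ respectively. This is an action of $H_e$ preserving the distribution of $(y_u,y_v)$. Note that $r_u$ sends $y_u$ to $y_u\rho(r_u)$ and $r_v$ sends $y_v$ to $y_v\rho(r_v)$.

\emph{Labels}.
For each $v$ choose a finite partition of $Y$, up to a null set, into \emph{cells} of positive measure and diameter at most $\tau$ which are permuted by $\rho(r_v)$. The cells of a pair $(y_u,y_v)$ are those containing its two points in the respective partitions. We will let $\tau\to0$ with $\epsilon$ fixed. All terms $o(1)$ and $O(\cdot)$ refer to this limit and are uniform.

We claim that for each edge $e=uv$ there is a finite $H_e$-set $W_e$ of \emph{labels}, with an invariant probability measure $\lambda_e$ of full support and with a pair of cells attached to each label, such that:
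\begin{enumerate}
\item[(a)] the cells of a random label are distributed as those of $(y_u,y_v)$;
\item[(b)] for every $w\in W_e$ and $g\in\{r_u,r_v,s_e\}$ there is a pair $x=(y,y\eta)$, $|\eta|<\epsilon$, such that $w$ has the cells of $x$ and $wg$ has the cells of $xg$.
\end{enumerate}
Define the record of a pair $x$ as the function on $\GEN{r_u,s_e}\cup\GEN{r_v,s_e}$ sending $g$ to the cells of $xg$. The distribution of the record is a measure on a finite set. It is invariant under $s_e$, and the distribution of the restriction to each of the two finite groups is invariant under that group. These are linear conditions with rational coefficients. So the measure is a positive combination of non-negative integral solutions, supported on records that occur. A multiple of such a solution counts the fibres of an equivariant map from a finite free $\GEN{s_e}$-set to the set of records. Apply Lemma~\ref{Lift} with $Q=\GEN{s_e}$, first for $Z=\GEN{r_u}$ and then for $Z=\GEN{r_v}$. This gives a finite $H_e$-set which satisfies (b), the cells of a point being the value of its record at $1$. The weighted disjoint union of these sets proves the claim.

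By (b), $r_v$ multiplies the cell of a label at $v$ exactly by $\rho(r_v)$. A \emph{labelling} is a family $(w_e)\in\prod W_e$ in which the labels of the edges at any vertex have the same cell at that vertex. Its \emph{star} at $v$ is the tuple $\mathbf w=(w_1,\dots,w_d)$ of the labels of $e_1,\dots,e_d$. More generally, any such tuple with a common cell at $v$ is called a star, and $r_v$ acts diagonally on stars.

Choose $(y_v)$ at random, take its cells, and choose the $w_e$ independently according to $\lambda_e$ conditioned on these cells. This defines a probability measure $\nu$ on labellings, whose marginal on $W_e$ is $\lambda_e$. Let $\nu_v$ be its marginal on stars at $v$. We want to change $\nu$ so that every $\nu_v$ becomes $r_v$-invariant.

\emph{The error}.
Fix $v$ and put
$$\theta(\mathbf w)=\tfrac13\left(\nu_v(\mathbf w)+\nu_v(\mathbf wr_v)+\nu_v(\mathbf wr_v^2)\right)-\nu_v(\mathbf w).$$
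We call a signed measure on stars \emph{balanced} if its marginal on each coordinate is zero. As the $\lambda_{e_i}$ are invariant, $\theta$ is balanced. Clearly $\theta\ge-\frac23\nu_v$.

For $w\in W_{e_i}$ let $\eta(w)$ be a value that $\eta_i$ takes on the cells of $w$. By (b), $\eta(wr_v)$ is within $O(\tau)$ of $\eta(w)$. Call a label \emph{outer} if its two cells contain points at distance greater than $\epsilon-\sqrt\tau$, and \emph{inner} otherwise. Call a star \emph{good} if it has at most one outer label, and \emph{bad} otherwise.

Let $\pi$ be the distribution on stars for which the cell at $v$ is that of $y_v$ and, given this cell, the $w_i$ are independent with distributions $\lambda_{e_i}$ conditioned on it. It is $r_v$-invariant. Suppose that $\mathbf w$ lies in the $\GEN{r_v}$-orbit of a good star. Then for all $i$ but at most one, the condition $|\eta_i|<\epsilon$ holds on the whole product of the two cells of $w_i$. Integrating over the cells we get
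$$\nu_v(\mathbf w)=\left(\frac{f(\eta(w_1),\dots,\eta(w_d))}{\prod_i f_i(\eta(w_i))}+o(1)\right)\pi(\mathbf w).$$
Hence
\begin{equation}\label{Good}
|\theta(\mathbf w)|=o(1)\pi(\mathbf w)\quad\text{and}\quad\pi(\mathbf w)=O(\nu_v(\mathbf w))\quad\text{for good }\mathbf w.
\end{equation}
A bad star has an outer label in a position different from any given $i$. Given $(y_v,y_{v_i})$, the probability that $|\eta_j|>\epsilon-2\sqrt\tau$ for some $j\ne i$ is $o(1)$. Together with (\ref{Good}) this yields
\begin{equation}\label{Rows}
\sum_{\mathbf w:\,w_i=w}|\theta(\mathbf w)|=o(1)\lambda_{e_i}(w)\quad\text{for all } i \text{ and all } w\in W_{e_i}.
\end{equation}

\emph{Extending stars to labellings}.
Divide the ball $|\eta|\le\epsilon$ into finitely many small pieces with non-empty interior, independently of $\tau$. Two pieces are adjacent if their closures meet, and a label $w$ belongs to the piece containing $\eta(w)$. A \emph{box} is the set of stars with a given cell at $v$ in which each $w_i$ belongs to a given piece, or to a given union of two adjacent pieces.

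If the pieces are small enough, then for small $\tau$ each box has a probability measure $k$, on the choices of cells for the vertices at distance at least $2$ from $v$, with the following properties for every $\mathbf w$ in the box:
\begin{enumerate}
\item[(c)] together with $\mathbf w$, any choice in the support of $k$ gives to the ends of each edge not containing $v$ two cells whose points are all at distance at most $\epsilon-\sqrt\tau$;
\item[(d)] if $\nu_v(\mathbf w)>0$, the conditional distribution of these cells under $\nu$, given $\mathbf w$, is at least $\frac9{10}k$.
\end{enumerate}
To see this, fix positions of $v,v_1,\dots,v_d$ corresponding to the box. Consider the placements of the other vertices in which the edges not containing $v$ are shorter than $\epsilon-\epsilon'$. Let $k$ be the normalized volume on the union of the products of cells meeting this set. If the pieces and cells are much smaller than $\epsilon'$, all placements in this union are allowed for all positions in the box. As $f$ is continuous and positive on a compact set, they account for at least $\frac9{10}$ of the allowed volume once $\epsilon'$ is small.

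A signed measure $\xi$ on a box now extends to a signed measure $\hat\xi$ on labellings: choose the remaining cells according to $k$, independently of the star, and then the remaining labels according to the $\lambda_e$ conditioned on their cells. As $\G$ has no cycles of length $3$ or $4$, the distribution of the star at a vertex $u\ne v$ depends on at most one of the $w_i$. Therefore, if $\xi$ is balanced, then $\hat\xi$ has zero marginal on the stars at every $u\ne v$.

\emph{The correction}.
Fix the cell at $v$. For a piece $a$, let $\gamma_{i,a}$ be $\lambda_{e_i}$ conditioned on the inner labels which have this cell and belong to $a$. Given the cell, these labels have probability bounded away from $0$. Fix a base piece $0$, and write $[x]$ for the unit mass at $x$. Let $\mathbf w$ be a star whose labels lie in the pieces $a_1,\dots,a_d$. The measure
\begin{equation}\label{First}
[\mathbf w]-\sum_i\left([w_i]-\gamma_{i,a_i}\right)\otimes\bigotimes_{j\ne i}\gamma_{j,a_j}-\bigotimes_j\gamma_{j,a_j}
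\end{equation}
is balanced and supported on a box.

In a product having one factor of total mass zero, replacing another factor $\gamma_{j,a}$ by $\gamma_{j,a'}$, with $a'$ adjacent to $a$, changes the product by a balanced measure. In this way we move all the $a_j$, $j\ne i$, to $0$ in the $i$-th middle term of (\ref{First}). We write the last product as $\bigotimes\gamma_{j,0}$ plus a telescoping sum of products with one factor $\gamma_{i,a}-\gamma_{i,a'}$, for adjacent $a,a'$, and treat these products likewise. Thus
$$[\mathbf w]-A(\mathbf w),\quad\text{where }A(\mathbf w)=\sum_i[w_i]\otimes\bigotimes_{j\ne i}\gamma_{j,0}-(d-1)\bigotimes_j\gamma_{j,0},$$
is a sum of boundedly many balanced measures, each supported on a box. Apart from the \emph{main term} $[\mathbf w]$, they consist of boundedly many \emph{auxiliary terms}. Each of these is, up to sign, a product of measures $\gamma_{j,a}$ in which at most one factor has been replaced by $[w_i]$.

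Extend each of these balanced measures using its box, multiply by $\theta(\mathbf w)$, and add over all stars $\mathbf w$. Call the result $\Theta_v$. Since $\theta$ is balanced, $\sum\theta(\mathbf w)A(\mathbf w)=0$. So $\Theta_v$ has marginal $\theta$ on the stars at $v$, and marginal zero on the stars at other vertices. Hence $\nu'=\nu+\sum_v\Theta_v$ has an $r_v$-invariant marginal at every $v$, and it has marginal $\lambda_e$ on every $W_e$.

We check that $\nu'\ge0$. The auxiliary terms are supported on good stars. By (\ref{Rows}) their absolute values, with the weights $|\theta(\mathbf w)|$, add up to at most $o(1)\pi$. By (\ref{Good}) and (d) they contribute at least $-o(1)\nu$ to $\Theta_v$, and so do the main terms of good stars. The main terms of bad stars contribute at least $-\frac23\cdot\frac{10}9\nu$. By (c), this last contribution is supported on labellings with at least two outer labels, all of them on edges containing $v$. A labelling has this property for at most one $v$. Therefore $\nu'\ge(\frac7{27}-o(1))\nu\ge0$ for small $\tau$.

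\emph{The finite set}.
Consider the conditions that the marginal on stars at each $v$ be $r_v$-invariant, and that the marginal on each $W_e$ be $s_e$-invariant. They are linear with rational coefficients and $\nu'$ satisfies them, so they have a non-zero solution in non-negative integers. View it as a finite set with maps to the $W_e$. By Lemma~\ref{Lift}, each $r_v$ acts on three copies of this set so that the maps to the $W_e$ with $v\in e$ are $r_v$-equivariant. Let $Q$ be the permutation group generated by the $r_v$. Taking the product with the regular $Q$-set, we make the action free. Now apply Lemma~\ref{Lift} for each $e=uv$, to the image of $\GEN{r_u,r_v}$ in $Q$, the group $\GEN{s_e}$ and the image of our set in $W_e$. On four copies of the set we get actions of all the $s_e$. The result is a finite $H(\G)$-set $\Omega$ with $H_e$-equivariant maps to the $W_e$.

Let $y(\omega)$ be a point of one of the cells of the labelling of $\omega$. All these cells lie within a fixed multiple of $\epsilon$ of $y(\omega)$. By (b), $y(\omega g)\in y(\omega)\rho(g)U$ for every generator $g$, provided that $\epsilon$ was chosen small enough.
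\end{proof}

\bigskip

We now choose the graph. Let $T$ be the triangulated annulus obtained from the rows $0,\dots,40$ of the triangular lattice by factoring out the translation through $3M$ edges along the rows. Its vertices have a proper colouring by $\Z/3$.

Let $N$ be a large prime. Archimedes' projection identifies the sphere $\C P^1$ minus its poles with a cylinder, preserving area. Draw $T$ on this cylinder by an affine map, with horizontal rows, so that every triangle has $1/N$ of the total area and the cap below row $0$ has $(N-1)/2N$ of it. We take $M$, of order $\sqrt N$, so that the triangles on the sphere tend to be equilateral as $N\to\infty$.

In the Hopf fibration $S^3\to\C P^1$, a loop enclosing a fraction $x$ of the area has holonomy $e^{\pm2\pi ix}$. So the horizontal lifts of edge paths, starting from one point, form a graph $\tilde T\subset S^3$ which is a $\Z/N$-cover of the $1$-skeleton of $T$. A cycle of length $3$ or $4$ in $T$ encloses one or two triangles, so $\tilde T$ has no such cycles.

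Choose adjacent vertices $v_+$ and $v_-$ of $\tilde T$ over row $18$. From now on $\G$ is the graph obtained from $\tilde T$ by removing the other vertices in the fibres of $v_+$ and $v_-$, and $H=H(\G)$. The vertices of $\G$ inherit their colours from $T$.

\begin{lemma}\label{Colour}
The edges of $\G$ can be coloured by $\Z/4$ so that the graphs $\G-v_+$ and $\G-v_-$ remain connected after deleting all vertices of any colour $a\in\Z/3$ and all edges of any colour $b\in\Z/4$. In particular $\G$ is connected.
\end{lemma}

\begin{proof}
Let $T_a$ be the plane graph obtained from $T$ by deleting the vertices of colour $a$. Each edge of $T$ lies in exactly one $T_a$. The faces of $T_a$ are two polar faces and the hexagons centred at the deleted vertices of rows $1,\dots,39$. Its dual edges lie on straight lines in three directions, numbered $1,2,3$, and each line crosses the annulus from one polar face to the other. Give an edge the colour $b$ of the direction of its dual edge, unless this dual edge crosses one of the heights $4b+\frac12$ and $4b+20+\frac12$. In that case give it the colour $0$. Lift the colouring to $\G$.

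Remove the images of $v_+$ and $v_-$ from $T_a$. The graph stays connected, and three or four hexagons, centred in rows $17$ to $19$, merge into one face. We claim that the dual edges of any colour $b$ form a forest. For $b=0$ they are pairwise disjoint and avoid the merged and polar faces. For $b\ne0$, each line of direction $b$ has been cut once below and once above the merged face. Two of the merged hexagons lie on a common line only if they were separated by a removed edge, so merging creates no cycle.

By planar duality, the graph left after deleting the edges of colour $b$ is connected. It has a face containing neither pole. This face consists of a positive number of triangles, less than $N$, so its boundary has non-trivial holonomy. As $N$ is prime, the preimage of the graph in $\tilde T$ is connected. Finally, if $v_\pm$ does not have colour $a$, its three edges over $T_a$ have colours $1,2,3$. One of them neither has colour $b$ nor ends at $v_\mp$, and it joins $v_\pm$ to this preimage.
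\end{proof}

Put $K_\pm=H(\G-v_\mp)$, $C=H(\G-\{v_+,v_-\})$ and $r_\pm=r_{v_\pm}\in K_\pm$. Given $(a,b)\in\Z/3\times\Z/4$, the \emph{step} of $r_v$ is $-2$ if $v$ has colour $a$, and $1$ otherwise. The step of $s_e$ is $-3$ if $e$ has colour $b$, and $1$ otherwise. Let $L$ be the $C$-set of the triples $(a,b,x)\in\Z/3\times\Z/4\times\Z$, where $r_v$ adds $1$ to $a$, $s_e$ adds $1$ to $b$, and every generator adds its step to $x$.

For a triple $m=(m_0,m_1,m_2)$ of positive integers, let $L^\pm_m$ be the $K_\pm$-set of the tuples $(k,a,b,x)\in\Z/3\times L$, defined by the same rules with two changes: $r_\pm$ also adds $1$ to $k$, and the steps of the generators of $C$ are multiplied by $m_k$. The defining relations hold because the steps of a generator add up to zero over a cycle, and because neither of two commuting generators changes the increment of the other. (Note that $r_\pm$ commutes with no generator of $C$.)

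\begin{lemma}\label{Fibre}
The group $C$ has finitely many orbits on $L$ and on $L^\pm_m$. The stabilizer in $K_\pm$ of every point of $L_m^\pm$ is finitely generated.
\end{lemma}

\begin{proof}
The action of $C$ commutes with translation of $x$ and is transitive on the pairs $(a,b)$. If $u$ has colour $a$ and $v$ does not, then $r_ur_v^{-1}$ fixes $(a,b)$ and changes $x$. This proves the first statement.

Fix $\omega\in L^\pm_m$, and for $g\in K_\pm$ let $h(g)$ be the last coordinate of $\omega g$. Form a square complex $X$ with vertex set $K_\pm$. For a generator $g'$, draw an edge from $g$ to $gg'$ whenever $h(gg')>h(g)$. Attach a square for each pair of such edges from $g$ whose generators commute. Each coset of the group generated by one generator spans a path, so $X$ is connected. The function $h$ extends affinely to the cells and is non-constant on edges.

Let $\omega g=(k,a,b,x)$. The ascending link of $g$ is the subdivision of $\G-v_\mp$ without the vertices of colour $a$ and the midpoints of the edges of colour $b$. The descending link is the same with $a-1$ and $b-1$. Every remaining midpoint keeps at least one end of its edge, so these links are connected, by Lemma~\ref{Colour}. By the Morse lemma \cite[Corollary~2.6]{BB}, the level sets of $h$ are connected.

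The subgroup of finite index of $K_\pm$ fixing the coordinates $k,a,b$ acts freely and cocompactly on $X$ by left multiplication. It changes $h$ by a homomorphism to $\Z$, whose kernel is the stabilizer of $\omega$. This kernel acts freely and cocompactly on a level set, so it is finitely generated.
\end{proof}

\begin{proposition}\label{Undecidable}
The group $H$ has a finitely generated subgroup with unsolvable membership problem.
\end{proposition}

\begin{proof}
Take a two-counter machine with unsolvable halting problem which empties its counters before halting, and encode the counters $x,y$ as $2^x3^y$ \cite[Chapter~14]{Min}. We get a finite set $\Lambda$ of states, with initial state $\ell_0$ and final state $\ell_1$, and finitely many rules on $\Lambda\times\Z$ of the form
$$(\ell,pn+i)\mapsto(\ell',p'n+i')\qquad(n\in\Z),$$
with $p,p'>0$. At most one rule applies to each point, and none applies to $(\ell_1,1)$. So $(\ell_0,n)$ leads to $(\ell_1,1)$ if and only if the two points are equivalent under the equivalence relation $\sim$ generated by the rules. Hence it is undecidable whether $(\ell_0,n)\sim(\ell_1,1)$. Adding an intermediate state for each rule, we may assume that $\sim$ is generated by finitely many \emph{links} $(\ell,n)\sim(\ell',pn+i)$, $n\in\Z$.

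Let $P=K_+*_CK_-$, $E=\GEN{r_+,r_-}$ and $s=s_{v_+v_-}$, so that $H=P*_E(E\times\GEN{s})$. We are going to realize $\sim$ by the orbits of $E$ in a $P$-set.

For $k=0,1,2$ write $(0,0,0,0)r_\pm^k=(k,k,0,x_k^\pm)$. The \emph{port} of $L^\pm_m$ of type $k$ and offset $i\in\Z$ is the embedding of $C$-sets
$$L\to L_m^\pm,\qquad(a,b,n)\mapsto(k,a,b,m_kn+i+x_k^\pm).$$
Its \emph{marked point} $n$ is the image of $(k,0,n)$. Two marked points of $L^\pm_m$ lie in the same $\GEN{r_\pm}$-orbit exactly when they have the same value of $m_kn+i$. We glue copies of the sets $L^+_m$ to copies of the sets $L^-_m$ by identifying ports of equal type. In each copy we use at most one port of each type, and we use it only once.

For each state $\ell$, glue a finite tree of copies of $L^+_{(1,1,1)}$ and $L^-_{(1,1,1)}$, with offsets $0$. Take it large enough to have many unused ports of types $0$ and $1$ on copies of $L^-_{(1,1,1)}$. The marked points $n$ of all its ports of offset $0$ are joined by $r_+$ and $r_-$. Fix one of these ports and call its marked points $[\ell,n]$. For each link $(\ell,n)\sim(\ell',pn+i)$ take a copy of $L^+_{(p,1,1)}$. Glue its port of type $0$ and offset $i$ to the tree of $\ell$, and its port of type $1$ and offset $0$ to the tree of $\ell'$, using ports of offset $0$ in the trees.

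We obtain a $C$-set $\Omega_0$, each orbit of which lies in a $K_+$-set, in a $K_-$-set, or in both. To each orbit $O$ lying in no $K_\pm$-set attach the induced set $O\times_CK_\pm$, and repeat this indefinitely with the new $C$-orbits. The result is a $P$-set $\Omega$. Since $\GEN{r_\pm}\cap C=1$, a reduced word in $r_+$ and $r_-$ that leaves $\Omega_0$ moves one level further away with each syllable. Inside $\Omega_0$, the $\GEN{r_\pm}$-orbit of a marked point meets glued ports only at their marked points. Therefore $[\ell,n]$ and $[\ell',n']$ lie in the same $E$-orbit if and only if $(\ell,n)\sim(\ell',n')$.

Let $A$ be the stabilizer of $\omega=[\ell_1,1]$ in $P$. By Bass--Serre theory, $A$ is the fundamental group of a graph of groups whose vertices are the $K_\pm$-orbits in $\omega P$ and whose edges are the $C$-orbits. The attached sets form trees in which every vertex group equals the group of the edge pointing towards $\Omega_0$, so they contribute nothing. By Lemma~\ref{Fibre}, what remains is a finite graph with finitely generated vertex groups. Thus $A$ is finitely generated.

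We claim that, for $g\in P$,
$$gsg^{-1}\in\GEN{A,s}\quad\text{if and only if}\quad\omega g\in\omega E.$$
If $\omega g\in\omega E$ then $g\in AE$, and $s$ centralizes $E$, so $gsg^{-1}\in\GEN{A,s}$. For the converse let $H$ act on $\Omega\times\Z/2$, with $P$ acting on the first coordinate, and with $s$ changing the second coordinate exactly at the points not over $\omega E$. Then $\GEN{A,s}$ fixes $(\omega,0)$, whereas $gsg^{-1}$ moves it if $\omega g\notin\omega E$.

By the proof of Lemma~\ref{Fibre}, some element of $C$ sends $[\ell_0,n]$ to $[\ell_0,n+q]$ for all $n$, with $q\ne0$ fixed. So in each residue class modulo $q$, either no $[\ell_0,n]$ lies in $\omega P$, or we can compute from $n$ an element $g_n\in P$ with $\omega g_n=[\ell_0,n]$. An algorithm for membership in $\GEN{A,s}$ would therefore decide whether $(\ell_0,n)\sim(\ell_1,1)$.
\end{proof}

\bigskip

It remains to represent $H$. The group ${\rm U}(2,1)$ acts on the closed unit ball of $\C^2$, whose centre we denote by $o$. Put
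$$\alpha=0.72,\qquad\kappa=\frac{\pi}{2\sqrt3\,N},\qquad\delta(x,x')=\frac{1-\GEN{x,x'}}{\kappa}.$$
Let $\rho(r_v)$ be a complex reflection of order $3$ with polar vector $((1+\alpha\kappa)v,1)$, where the vertex $v$ is viewed as a point of $S^3$. For $e=uv$, let $\rho(s_e)$ be a complex reflection of order $4$ whose polar vector is orthogonal to those of $\rho(r_u)$ and $\rho(r_v)$. For large $N$ this vector is positive, as the limit below shows. This defines $\rho:H\to{\rm U}(2,1)$, and we write $gx$ for $\rho(g)x$.

Recall that $|\delta|^{1/2}$ satisfies the triangle inequality \cite[Proposition~5.1.2]{Ru}. Moreover, by \cite[Theorem~2.2.2]{Ru},
\begin{equation}\label{Inversion}
|\delta(gx,go)|\,|\delta(x,g^{-1}o)|=\mu(g),\quad\text{where }\mu(g)=(1-|go|^2)/\kappa^2 .
\end{equation}

We describe the limit as $N\to\infty$. Move a vertex to $(0,1)$ by a unitary map, and use the coordinates $x=(\sqrt{2\kappa}\,z,1-\kappa a)$. Then $\delta(x,x')=a+\bar a'-2z\bar z'-\kappa a\bar a'$. In the limit the last term disappears and the ball becomes the domain $\re a\ge|z|^2$. In homogeneous coordinates $(a,z,1)$, the point $o$ tends to $\infty=(1,0,0)$. We write $(z,t)$ for the boundary point with $a=|z|^2+it$, so that
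$$\delta\left((z,t),(z',t')\right)=|z-z'|^2+i\left(t-t'-2\im z\bar z'\right).$$
Along a subsequence, $\tilde T$ converges to part of the lift of a triangular lattice of side $2$ in the $z$-plane. Adjacent vertices have $\im\delta=0$. The vertices over one lattice point differ in $t$ by the multiples of $2\pi/(N\kappa)=4\sqrt3$, which is the holonomy of one triangle. The polar vectors for the vertices $(0,0)$ and $(2,0)$ tend to $(-\alpha,0,1)$ and $(4-\alpha,2,1)$. So the one for the edge joining them tends to the positive vector $(\alpha,1,1)$.

\begin{lemma}\label{Disjoint}
In the limit domain, let $c$ and $c'$ be boundary points with $\delta(c',c)=D^2+iJ$. The sets $|\delta(\cdot,c)|\le R$ and $|\delta(\cdot,c')|\le R'$ are disjoint if
$$\sqrt R+\sqrt{R'}<|D^2+iJ|^{1/2}\qquad\text{or}\qquad R+R'<\Delta:=\frac{D^2}{2\sqrt3}+\frac{|J|}2 .$$
\end{lemma}

\begin{proof}
The first case is the triangle inequality. For the second we may assume that $c=(0,0)$ and $c'=(D,J)$, with $D,J\ge0$. Let $\delta_1=\delta(x,c)$ and $\delta_2=\delta(x,c')$, and let $y$ be the imaginary part of the coordinate $z$ of $x$. Then
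$$2|\delta_1|+2|\delta_2|\ge\sqrt3\re(\delta_1+\delta_2)+\im(\delta_1-\delta_2)\ge\sqrt3\left(\tfrac12D^2+2y^2\right)+J+2Dy\ge2\Delta. \qedhere$$
\end{proof}

A \emph{block} is an element $r_v^j$, $s_e^k$ or $r_v^js_e^k$, with $v\in e$, $j\in\{1,2\}$ and $k\in\{1,2,3\}$. Blocks of the last form are called \emph{double} and the others \emph{single}. The \emph{support} of a block is the corresponding set of one or two vertices of the subdivision of $\G$. A pair of blocks $(\beta,\beta')$ is \emph{admissible} if their supports are disjoint and no generator in $\beta'$ commutes with all the generators in $\beta$. Every non-trivial element of $H$ has a \emph{normal form} $\beta_1\cdots\beta_l$ in which all the pairs $(\beta_j,\beta_{j+1})$ are admissible: write it with as few syllables as possible and move each syllable into the leftmost possible block.

For a block $\beta$ put
$$X_\beta=\{x:|\delta(x,\beta o)|\le R_\beta\},\qquad X'_\beta=\{x:|\delta(x,\beta^{-1}o)|\le R'_\beta\},$$
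with the following radii.
$$\begin{array}{c|cccc}
\beta & r_v^j & s_e^k & r_v^js_e^{\pm1} & r_v^js_e^2\\\hline
R_\beta & 0.64 & 0.325 & 0.45 & 0.45\\
R'_\beta & 1.09 & 0.49 & 0.24 & 0.16
\end{array}$$

\begin{lemma}\label{PingPong}
If $N$ is large then, for every admissible pair $(\beta,\beta')$, the set $\beta X_{\beta'}$ is contained in the interior of $X_\beta$ relative to the closed ball.
\end{lemma}

\begin{proof}
By (\ref{Inversion}) it is enough to show that $\mu(\beta)<R_\beta R'_\beta$ and $X_{\beta'}\cap X'_\beta=\emptyset$. It is enough to do this in the limit. Indeed, the sets are closed and stay at bounded $\delta$-distance from their supports, so counterexamples for arbitrarily large $N$ would give one in the limit.

\emph{The centres}.
Consider the vertex $(0,0)$ and the edge with midpoint $(1,0)$. For powers of their generators with non-trivial eigenvalues $\lambda$ and $\lambda'$, put
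$$S=\frac{2\alpha}{1-\lambda}=0.72\left(1\pm\frac i{\sqrt3}\right),\qquad W=\frac{2(1-\alpha)}{1-\lambda'}\in\{0.28,\ 0.28(1\pm i)\}.$$
The double block sends $\infty$ to
$$(1,0,0)+S^{-1}(-\alpha,0,1)+W^{-1}(\alpha,1,1),$$
and for a single block one of the last two terms is omitted. The limit of $\mu$ is the inverse square of the modulus of the last coordinate. For the four columns above it is at most $0.6912$, $0.1568$, $0.1065$ and $0.0463$, which is less than $R_\beta R'_\beta$ in each case.

The centres of the sets of single blocks are $(0,\pm0.72/\sqrt3)$ for the vertex, and $(1,0)$ or $(1,\pm0.28)$ for the edge. The six centres $c=(z,t)$ of double blocks appear in the following table. The last two rows are those with $s_e^2$. Here $\zeta=e^{\pi i/3}$ and
$$x_{-2}=(2\zeta,0),\ \ x_{-1}=(\zeta,0),\ \ x_0=(0,0),\ \ x_1=(1,0),\ \ x_2=(2,0),\ \ x_3=(1+\zeta,2\sqrt3)$$
are consecutive vertices of the subdivision over the boundary of one triangle. The real and imaginary parts are correct to within $0.001$.
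{\scriptsize
$$\setlength{\arraycolsep}{3pt}
\begin{array}{cr|cccc|c}
z & t & \delta(c,x_{-1}) & \delta(c,x_{-2}) & \delta(c,x_2) & \delta(c,x_3) & \Delta>\\\hline
.762+.312i & .324 & .376+1.332i & 2.072+2.340i & 1.629-.925i & .851-2.757i & .81\\
.762-.312i & -.324 & 1.457+1.309i & 4.236+2.942i & 1.629+.925i & 1.932-1.530i & 1.15\\
.680+.057i & -.092 & .686+1.029i & 2.907+2.149i & 1.746-.321i & 1.326-2.550i & .73\\
.680-.057i & .092 & .885+1.327i & 3.305+2.562i & 1.746+.321i & 1.525-2.022i & .94\\
.761+.099i & .171 & .656+1.390i & 2.723+2.609i & 1.544-.226i & 1.134-2.273i & .93\\
.761-.099i & -.171 & 1.000+1.247i & 3.411+2.665i & 1.544+.226i & 1.477-2.019i & .97
\end{array}$$}%
The centres for the support $\{x_1,x_2\}$ are the points $(2-z,t-4\im z)$. Those for $\{x_{-1},x_{-2}\}$ are the points $(\zeta(2-z),t-4\im z)$. The last column bounds $\Delta$ between $c$ and each of the latter six points.

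\emph{Reduction to one triangle}.
We apply Lemma~\ref{Disjoint} with $R=R_{\beta'}$ and $R'=R'_\beta$. As $R+R'\le1.73<\sqrt3$, we are done if $|J|\ge2\sqrt3$. Changing the lift of one support changes $J$ by a multiple of $4\sqrt3$, so for given projections at most one relative position has to be examined. If the projections of the supports meet, this position is the one in which the supports meet, because there $|J|<3$. Such a pair is not admissible.

Suppose that the projections are disjoint and do not lie on a common triangle. Then $D>1.22$ for two double blocks, $D>1.378$ for a double block and a midpoint, and $D>2.2$ for a double block and a vertex. (The minima are the distances from the first $z$ in the table to $2\zeta-z$, $\zeta^2$ and $2\zeta^2$.) For two midpoints $D\ge\sqrt3$, and for the other single blocks $D\ge2$. In each case $D>\sqrt R+\sqrt{R'}$.

\emph{Supports over one triangle}.
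Two adjacent single blocks have $|J|<1$ and are not admissible. The remaining positions are, up to symmetry and order, the following ones. The bounds come from the table, after reducing $|J|$ by at most $0.416$ for a single block at a vertex and by at most $0.28$ for a single block at a midpoint.
$$\begin{array}{c|c|c}
\text{supports} & \text{centres} & \text{radii}\\\hline
x_0,\ x_2 & D=2 & \sqrt R+\sqrt{R'}<1.85\\
x_0,\ x_3 & D=\sqrt3 & \sqrt R+\sqrt{R'}<1.62\\
x_1,\ x_{-1} & \Delta>0.87 & R+R'=0.815\\
\{x_0,x_1\},\ x_{-1} & \Delta>0.57 & R+R'\le0.565\\
\{x_0,x_1\},\ x_{-2} & \Delta>1.55 & R+R'\le1.54\\
\{x_0,x_1\},\ x_3 & \Delta>1.18 & R+R'\le0.94\\
\{x_0,x_1\},\ x_2\ \text{(rows 1--4)} & |\delta|>1.70 & (\sqrt R+\sqrt{R'})^2<1.67\\
\{x_0,x_1\},\ x_2\ \text{(rows 5, 6)} & |\delta|>1.54 & (\sqrt R+\sqrt{R'})^2=1.44\\
\{x_0,x_1\},\ \{x_{-1},x_{-2}\} & \Delta>0.73 & R+R'\le0.69\\
\{x_1,x_2\},\ \{x_{-1},x_{-2}\} & 1.4<|J|<4.2 & R+R'\le0.69
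\end{array}$$
In the lines pairing $\{x_0,x_1\}$ with $x_{-1}$ or $x_2$, admissibility forces $\beta$ to be the double block, and we have used this to bound the radii. The first two lines do not depend on the lift. In the last line $\Delta>0.7$ for every lift. In the other lines $|J|<2\sqrt3$, so we have examined the right lift. Thus Lemma~\ref{Disjoint} applies in all cases.
\end{proof}

We fix a prime $N$ for which Lemma~\ref{PingPong} holds and $1/\kappa>2$. This fixes the group $H$.

\begin{theorem}\label{Main}
Let $G=G_1\times G_2$, where $G_1$ is either $\PU(p,q)$ with $p\ge2$ and $q\ge1$, or $\PGL_n(\C)$ with $n\ge3$, and $G_2$ is a connected Lie group, possibly trivial. Then every cocompact lattice $\Gamma$ of $G$ contains a copy of a subgroup of finite index of $H$. Consequently $\Gamma$ has a finitely generated subgroup with unsolvable membership problem, and $\Gamma$ is not subgroup separable.
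\end{theorem}

\begin{proof}
Put $n=p+q$ in the unitary case. Extend the matrices $\rho(g)$ by the identity to $\C^n$, and view $\rho$ as a homomorphism to $G_1\subseteq G$. It is flexible. Indeed, for $e=uv$ and $\eta$ near $1$, the space $\C^n$ is the direct sum of the common fixed space of the reflections $\rho(r_u)$ and $\eta\rho(r_v)\eta^{-1}$ and the plane spanned by their polar vectors. The sum is orthogonal in the unitary case. Let $s_e(\eta)$ be the identity on the plane, and on the fixed space a reflection of order $4$ which varies continuously from $\rho(s_e)$ and is unitary in the unitary case.

Apply Proposition~\ref{Perturb} with a small neighbourhood $U$. For a generator $g$ write $y(\omega g)=y(\omega)\sigma(\omega,g)$, with $\sigma(\omega,g)\in\rho(g)U$. The product of these elements along a defining relation is close to $1$ and fixes a point of the compact space $\Gamma\backslash G$, so it equals $1$. Hence $\sigma$ extends to $\Omega\times H$ with
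$$\sigma(\omega,gg')=\sigma(\omega,g)\sigma(\omega g,g'),\qquad y(\omega g)=y(\omega)\sigma(\omega,g).$$
The stabilizer $H'$ of a point $\omega$ has finite index in $H$, and $\sigma(\omega,\cdot)$ is a homomorphism from $H'$ to a conjugate of $\Gamma$. We show that, for small $U$, we have $\sigma(\omega,g)\ne1$ whenever $g\ne1$.

Let $\beta_1\cdots\beta_l$ be a normal form of $g$. By Lemma~\ref{PingPong}, the sets $Z_j=\beta_1\cdots\beta_{j-1}X_{\beta_j}$ decrease, and the hyperbolic distance from $Z_{j+1}$ to the complement of $Z_j$ is bounded below by a positive constant. Moreover $go\in Z_l$, while $o\notin Z_1$ because $\delta(o,\cdot)=1/\kappa$. Thus $go\ne o$, and normal forms give uniform quasi-geodesics in the complex hyperbolic plane. The matrix $\rho(g)$ has singular values $e^t,1,\dots,1,e^{-t}$, with $t$ proportional to the distance from $o$ to $go$. So $\|\rho(g)\|\to\infty$ uniformly as $l\to\infty$. By the stability of quasi-geodesics, there is $c\in(0,1)$ such that
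$$\|\rho(g'g'')\|\ge c\,\|\rho(g')\|\,\|\rho(g'')\|$$
for any two consecutive segments $g',g''$ of a normal form.

Fix $\epsilon$ much smaller than $c^2$, and then a large integer $l_0$. If $l\ge l_0$, cut the normal form into segments $g_1,g_2,\dots$ of lengths between $l_0$ and $2l_0$. For $U$ small, the $G_1$-component of $\sigma(\omega,g)$ is represented by a product $A_1A_2\cdots$, where $|\det A_j|=1$ and $A_j$ is as close as we wish to $\rho(g_j)$. Hence there are unit vectors $u_j,w_j$ such that
$$\left\|A_j/\|A_j\|-u_jw_j^*\right\|\le\epsilon,\qquad|w_j^*u_{j+1}|\ge c/2,\qquad\|A_j\|\ge8/c .$$
So $A_j$ multiplies by at least $2$ the length of any vector making an angle at most $c/8$ with $\C u_{j+1}$, and the image makes an angle at most $c/8$ with $\C u_j$. Starting with the last $w_j$, we see that the product has norm at least $2$. Therefore it is not scalar. The elements $g\ne1$ with $l<l_0$ are finitely many and satisfy $go\ne o$, so for them $\sigma(\omega,g)\ne1$ once $U$ is small. Thus $H'$ embeds in $\Gamma$.

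Let $B$ be the subgroup given by Proposition~\ref{Undecidable}. Then $B\cap H'$ has finite index in $B$, so it is finitely generated. Its membership problem in $H'$ is unsolvable, as otherwise finitely many coset representatives would solve that of $B$ in $H$. Hence its membership problem in $\Gamma$ is unsolvable. Since $H'$ is finitely presented, Mal'cev's theorem shows that $B\cap H'$ is not separable in $H'$, and so it is not separable in $\Gamma$.
\end{proof}

Combining this with the known results on real hyperbolic lattices we obtain a classification in rank one. The case of $\PGL_n(\C)$ applies to units of orders, with no use of the congruence subgroup property.

\begin{theorem}\label{Consequences}
\begin{enumerate}
\item A cocompact arithmetic lattice of a simple linear Lie group $G$ of real rank one is subgroup separable if and only if $G$ is locally isomorphic to $\SL_2(\R)$ or $\SL_2(\C)$.
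\item Let $R$ be an order in a finite dimensional rational division algebra $D$ of degree $n\ge3$ whose centre is not totally real. Then $R^*$ has a finitely generated subgroup with unsolvable membership problem.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Subgroup separability passes to subgroups and to overgroups of finite index. The positive cases are \cite{Sc} and \cite{Ag}. The groups $\SO(n,1)$, $n\ge4$, are covered by \cite{S1,S2,BSS}. The arithmetic lattices of ${\rm Sp}(n,1)$ and $F_4^{-20}$ come from diagonal Hermitian forms over quaternion and octonion algebras. Restricting to two coordinates, one sees that they virtually contain arithmetic lattices of $\SO(4,1)$ and $\SO(8,1)$ respectively. The remaining groups are the $\PU(n,1)$ with $n\ge2$, to which Theorem~\ref{Main} applies.

(2) The group $\SL_1(R)$ is a cocompact lattice of $\SL_1(D\otimes\R)$, which has a direct factor $\SL_n(\C)$. So a torsion-free subgroup of finite index of $\SL_1(R)$ is a cocompact lattice of a group $\PGL_n(\C)\times G_2$, and Theorem~\ref{Main} applies.
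\end{proof}

Two families lie outside our argument. The first consists of the non-uniform lattices of $\PU(n,1)$, because Proposition~\ref{Perturb} uses compactness to have finitely many labels. A version of that proposition for finite covolume would remove the word ``cocompact'' from Theorem~\ref{Consequences}(1). The second consists of the unit groups of orders in quaternion algebras, such as the groups $\SL_1(\HQ(\Z[\zeta_p]))$ of \cite{RRZ}. Their ambient Lie groups contain no copy of ${\rm SU}(2,1)$, so the representation $\rho$ is not available there.

\end{document}
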